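\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Perf}{\mathrm{Perf}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\THH}{\mathrm{THH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\hgt}{\mathrm{ht}}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremLET}{Theorem}
\renewcommand{\thetheoremLET}{\Alph{theoremLET}}
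\newtheorem{corollaryLET}[theoremLET]{Corollary}
\theoremstyle{definition}
\newtheorem{definitionLET}[theoremLET]{Definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\title{Coinduction and redshift in equivariant algebraic $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Algebraic $K$-theory raises the chromatic height of a commutative ring spectrum by one. We solve the corresponding problem for a commutative ring $G$-spectrum $R$, where $G$ is any finite group, by giving an exact formula for the height of the geometric fixed points of its equivariant $K$-theory. The formula involves only those $\Phi^N R$ for which $G/N$ is cyclic, and it discards their coinduced parts. A quotient of order prime to $p$ contributes a shift by one, while a quotient of order divisible by $p$ contributes no shift. We also prove an equivariant purity theorem.
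\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a prime $p$. The \emph{height} $\hgt(X)$ of a spectrum is the supremum of the $n \geq 0$ with $L_{T(n)}X \neq 0$, and is $-1$ if there are none. The redshift conjecture of Ausoni and Rognes \cite{AR08} predicts that algebraic $K$-theory raises height by one. For commutative ring spectra $A$ with $\hgt(A) \geq 0$, the equality $\hgt\, K(A) = \hgt(A)+1$ is now a theorem. The upper bound is due to Land--Mathew--Meier--Tamme \cite{LMMT24} and Clausen--Mathew--Naumann--Noel \cite{CMNN24}, and the lower bound to Yuan \cite{Yua21} and Burklund--Schlank--Yuan \cite{BSY22}.

Now let $G$ be a finite group. The chromatic complexity of a genuine $G$-spectrum $X$ is measured by a function, $H \mapsto \hgt(\Phi^H X)$, where $\Phi^H$ denotes geometric fixed points \cite{BS17,BHLM26}. A commutative ring $G$-spectrum $R$ has an equivariant algebraic $K$-theory $K_G(R)$, whose $H$-fixed points are the $K$-theory of compact $R$-modules in $H$-spectra \cite{Bar17,BGS20,HR26}. The equivariant redshift problem is to compute the height function of $K_G(R)$ from $R$. As far as we know, it has not been solved for any nontrivial group. Since $K_G$ commutes with restriction to subgroups, it is enough to treat $\Phi^G K_G(R)$.

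The obvious guess is $\hgt\, \Phi^G K_G(R) = \hgt\, \Phi^G R + 1$. This is false, and the correct statement has a parallel in Wisdom's work on Tambara functors \cite{Wis25}. He shows that a Tambara functor is coinduced as soon as its bottom level is. The mechanism is that the norm is multiplicative and constant on orbits, so it kills every idempotent $d$ which is orthogonal to one of its translates. The unit is then a sum of proper transfers. Modulo transfers, only the part of the bottom level which is not coinduced survives; Wisdom calls this part \emph{clarified}.

Idempotents orthogonal to a translate are likewise killed by the universal map of ring spectra which is constant on the orbits of an automorphism.

\begin{definitionLET}
Let a finite cyclic group with generator $g$ act on a commutative ring spectrum $A$. The \emph{fixed locus} $\Fix(A)$ is the coequalizer of $\mathrm{id}, g : A \to A$ in commutative ring spectra. Equivalently, it is the twisted Hochschild homology $\THH(A;g)$.
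\end{definitionLET}

The fixed locus vanishes when $A$ is coinduced from a proper subgroup, and its height does not depend on $g$ (Lemma \ref{lem:fix}). Our main result says that these heights determine the answer. Put $\epsilon(w) = 1$ if $p \nmid w$ and $\epsilon(w) = 0$ if $p \mid w$.

\begin{theoremLET}[cf. Theorem \ref{thm:main}]\label{thm:B}
Let $G$ be a finite group and $R$ a commutative ring $G$-spectrum with $\hgt\,\Phi^G R \geq 0$. Then
\[
\hgt\, \Phi^G K_G(R) \;=\; \max_{N} \Big( \hgt\, \Fix(\Phi^N R) + \epsilon(|G/N|) \Big),
\]
where $N$ runs through the normal subgroups of $G$ with $G/N$ cyclic. Without the hypothesis on $\Phi^G R$, the formula holds whenever either side is at least $2$.
\end{theoremLET}

For the trivial group this is the redshift theorem, with the same hypothesis; we use that theorem in the proof. In general the term $N = G$ is the obvious guess. It sometimes dominates, but each of the two other kinds of term can dominate as well.

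\begin{corollaryLET}[cf. Section \ref{subsec:examples}]
The equality $\hgt\,\Phi^G K_G(R) = \hgt\,\Phi^G R+1$ holds, provided that $\hgt\,\Phi^G R \geq 0$, in each of the following cases.
\begin{enumerate}
\item $G$ is perfect.
\item $R$ is inflated from the trivial group.
\item $G$ is an abelian $p$-group and $R$ is Borel-equivariant Lubin--Tate theory.
\end{enumerate}
On the other hand, for every $G$ of prime order there are $R$ with $\Phi^G R = 0$ for which $\Phi^G K_G(R)$ has any prescribed height $\geq 2$.
\end{corollaryLET}

Much of the argument does not use commutativity, and it yields an equivariant version of the purity theorem of \cite{LMMT24,CMNN24}.

\begin{theoremLET}[cf. Theorem \ref{thm:purity}]
Let $m \geq 2$ and let $f$ be a map of associative ring $G$-spectra. Suppose that $\Phi^N f$ is a $T(m)$-equivalence for each normal $N$ with $G/N$ cyclic, and is also a $T(m-1)$-equivalence if $|G/N|$ is prime to $p$. Then $\Phi^G K_G(f)$ is a $T(m)$-equivalence.
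\end{theoremLET}

When $R$ has multiplicative norms the formula simplifies, and we obtain a $K$-theoretic counterpart of Wisdom's detection theorem.

\begin{corollaryLET}[cf. Corollary \ref{cor:normed}]
Let $G$ be cyclic of order prime to $p$, let $R$ be a commutative ring $G$-spectrum with all norms, and let $m \geq 2$. Then $\Phi^G K_G(R)$ is $T(m)$-acyclic if and only if the fixed locus of the underlying ring of $R$ is $T(m-1)$-acyclic.
\end{corollaryLET}

The closest earlier work is \cite{CMNN24}. Its descent theorems show that, for a finite group acting on an $L_n^f$-local category, the $T(n+1)$-local $K$-theory is controlled by the cyclic subgroups of order prime to $p$. Descent along $T(n)$-local Galois extensions is proved there for $p$-groups, and has been announced for all finite groups by Burklund and Clausen (see \cite[Remark 3.30]{Jin26}). We neither use nor claim that result. These theorems give sufficient conditions for vanishing at the top height $n+1$. Theorem \ref{thm:B} gives a necessary and sufficient condition at every height $\geq 2$, for arbitrary genuine equivariant rings.

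Several of our ingredients come from elsewhere. The reduction from $K$-theory to topological cyclic homology follows \cite{LMMT24,CMNN24}. For untwisted group rings, the fact that $\TC$ is assembled from cyclic subgroups is due to L\"uck--Reich--Rognes--Varisco \cite{LRRV19}, and the cofiber of the assembly map for $C_p$ was computed by Hesselholt and Nikolaus \cite{HN20}. Proposition \ref{prop:divisible} extends the latter computation. The role of fixed loci is familiar from Thomason's localization theorem \cite{Tho92}.

\vspace{3mm}

\noindent \textbf{Contents.} Section 2 reviews what we need about chromatic and equivariant $K$-theory. Section 3 treats twisted group rings modulo proper transfers, and contains most of the work. Section 4 assembles these computations into the redshift and purity theorems. Section 5 treats normed rings and gives examples.

\section{Review of chromatic and equivariant $K$-theory}

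Categories are $\infty$-categories. A \emph{ring} is an $\mathbb{E}_1$-ring and a \emph{commutative ring} is an $\mathbb{E}_\infty$-ring, in spectra or in the category $\Sp_G$ of genuine $G$-spectra. Norms are not assumed unless they are mentioned. We take $T(0) = \Q$, write $\bT$ for the circle group, and use nonconnective $K$-theory.

\begin{theorem}\label{thm:classical}
Let $A$ be a commutative ring and $n \geq 0$.
\begin{enumerate}
\item If $L_{T(n)}A = 0$ then $L_{T(n+1)}A = 0$ \cite{Hah16}.
\item If $n \geq 1$ and $L_{T(n)}A \neq 0$, then there is a map of commutative rings from $A$ to a height $n$ Lubin--Tate theory with algebraically closed residue field \cite{BSY22}.
\item If $L_{T(n)}A \neq 0$ then $L_{T(n+1)}K(A) \neq 0$ \cite{Yua21,BSY22}.
\item If $n \geq 1$ and $L_{T(n)}A = 0$ then $L_{T(n+1)}K(A) = 0$ \cite[Theorem A]{CMNN24}.
\end{enumerate}
\end{theorem}

We only need $\TC$ after $p$-completion, so we only record the Frobenius $\varphi : X \to X^{tC_p}$ of a cyclotomic spectrum.

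\begin{theorem}\label{thm:trace}
Let $m \geq 2$.
\begin{enumerate}
\item A map of rings which is a $T(m)$- and a $T(m-1)$-equivalence induces a $T(m)$-equivalence on $K$-theory \cite{LMMT24,CMNN24}.
\item For a connective ring $A$, the trace $K(A) \to \TC(A)$ is a $T(m)$-equivalence. (By \cite{DGM13} its fiber depends only on $\pi_0 A$. That fiber is a $K(\Z)$-module, so it is $T(m)$-acyclic by \cite{Mit90}.)
\item The functor $\TC/p$ preserves colimits of connective cyclotomic spectra \cite[Section 2]{CMM21}.
\item For a connective cyclotomic spectrum $X$, $\TC(X)$ is $p$-adically the fiber of $\varphi^{h\bT} - \mathrm{can} : X^{h\bT} \to X^{t\bT}$ \cite{NS18}.
\end{enumerate}
\end{theorem}

We use two further standard facts about Morava $K$-theory $K(m)$, for $m \geq 1$. By the nilpotence theorem, a ring is $T(m)$-acyclic if and only if it is $K(m)$-acyclic. Also, homotopy orbits and homotopy fixed points of finite groups agree $K(m)$-locally \cite{HS96}.

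Next we set up notation for working modulo proper transfers. Let $\cP$ be the family of proper subgroups of $G$. Its classifying $G$-space $E\cP$ has contractible $L$-fixed points for $L \neq G$ and no $G$-fixed points.

\begin{definition}
Let $M$ be a covariant functor from finite $G$-sets to spectra, or to cyclotomic spectra, which sends disjoint unions to sums. Define
\[
M^\Phi := \mathrm{cofib}\Big( \colim_{G/L,\ L \neq G} M(G/L) \to M(G/G) \Big),
\]
where the colimit is over the category of proper orbits.
\end{definition}

Such an $M$ extends uniquely to a colimit-preserving functor on genuine $G$-spaces, and $M^\Phi$ is the cofiber of $M(E\cP) \to M(\ast)$. If $M$ records the fixed points and transfers of a $G$-spectrum, then $M^\Phi$ is its geometric fixed point spectrum.

\begin{lemma}\label{lem:normal}
Let $H \subset G$ have Weyl group $W$, let $M$ be a functor as above on finite $W$-sets, and put $M'(X) = M(X^H)$ for finite $G$-sets $X$. Then $(M')^\Phi \simeq M^\Phi$ if $H$ is normal in $G$, and $(M')^\Phi = 0$ otherwise.
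\end{lemma}

\begin{proof}
The functor $X \mapsto X^H$ from genuine $G$-spaces to genuine $W$-spaces preserves colimits, so $M'(E\cP) = M(E\cP^H)$. For $H \subset L \subset N_G(H)$, the $L/H$-fixed points of $E\cP^H$ are $E\cP^L$. Hence $E\cP^H$ is $W$-equivariantly contractible if $N_G(H) \neq G$. If $N_G(H) = G$, it is the classifying space of the proper subgroups of $W$.
\end{proof}

\begin{lemma}\label{lem:burnside}
Suppose $p \nmid |G|$. Let $e$ be the idempotent of the $p$-local Burnside ring with mark $1$ at $G$ and mark $0$ at all proper subgroups. For any $p$-local $G$-spectrum $M$, the map $e M^G \to \Phi^G M$ is an equivalence.
\end{lemma}

\begin{proof}
The element $e$ restricts to zero on proper subgroups, so it kills the colimit over proper orbits. It acts on $\Phi^G M$ through its mark at $G$, which is $1$.
\end{proof}

Let $\cM$ be a small idempotent complete stable category which is a module over the category $\Sp_G^\omega$ of compact $G$-spectra. For a finite $G$-set $X$, let $\cM(X)$ be the category of compact modules in $\mathrm{Ind}(\cM)$ over the commutative ring $D(X_+)$. These categories form a Mackey functor under restriction and its two-sided adjoint. Therefore $X \mapsto K(\cM(X))$ is a genuine $G$-spectrum $K_G(\cM)$, and likewise for $\THH$; see \cite{Bar17,BGS20}, \cite[Section 2]{CMNN24} and \cite{HR26}. We need two formal properties.
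\begin{itemize}
\item $K_G$ sends Verdier sequences of $\Sp_G^\omega$-modules to fiber sequences.
\item $K_G$ is lax symmetric monoidal. In particular, a symmetric monoidal functor of commutative $\Sp_G^\omega$-algebras induces a map of commutative rings on $\Phi^G K_G$.
\end{itemize}
For a ring $R$ in $\Sp_G$, we put $\Perf_G(R) := \Mod_R(\Sp_G)^\omega$ and $K_G(R) := K_G(\Perf_G(R))$.

\section{Twisted group rings modulo transfers}

In this section $W$ is a finite group and $A$ is a ring spectrum with a $W$-action. For a finite $W$-set $Y$, define
\[
\cC_A(Y) := \Big( \bigoplus_{Y} \Perf(A) \Big)_{hW},
\]
where the colimit is taken in idempotent complete stable categories. This is covariant in $Y$. We have $\cC_A(W/L) = \Perf(A \rtimes L)$, where the twisted group ring $A \rtimes L$ has underlying spectrum $\bigoplus_L A$. Moreover $\cC_A$ is the functor $Y \mapsto \cM(Y)$ for the $\Sp_W^\omega$-module $\cM = \Mod_A(\Fun(BW,\Sp))^\omega$.

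For $F$ one of $K$, $\TC$ and $\THH$, we write
\[
F^\Phi(A,W) := (F \circ \cC_A)^\Phi .
\]
Our goal is to decide when $K^\Phi(A,W)$ is $T(m)$-acyclic. Section \ref{subsec:idem} computes $\THH^\Phi$ by an argument with idempotents, and Section \ref{subsec:K} passes to $K$-theory.

\subsection{Idempotents and fixed loci}\label{subsec:idem}

For $g \in W$, let $A_g$ be the diagonal bimodule with right action twisted by $g$, and put $\THH(A;g) := \THH(A;A_g)$. The centralizer $Z(g)$ acts on this spectrum. It is the underlying spectrum of the norm to the circle studied in \cite{ABG18}.

If $A$ is commutative, then $\THH(A;g)$ is the pushout of $(1,1)$ and $(1,g) : A \otimes A \to A$. It is therefore the coequalizer of $1$ and $g$, or equivalently the colimit in commutative rings of the diagram $B\Z \to \mathrm{CAlg}$ given by $g$. In this case $Z(g)$ acts by ring maps, and $A \to \THH(A;g)$ is $Z(g)$-equivariant.

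\begin{lemma}\label{lem:fix}
Let $A$ be commutative and $W = \langle g \rangle$, and write $\Fix(A) = \THH(A;g)$.
\begin{enumerate}
\item The group $W$ acts trivially on $\pi_* \Fix(A)$.
\item For each $n$, the vanishing of $L_{T(n)}\Fix(A)$ does not depend on the generator $g$.
\item We have $\hgt\,\Fix(A) \leq \hgt(A)$, with equality if $g$ is homotopic to the identity as a map of commutative rings.
\item If $d \in \pi_0 A$ is an idempotent and $d \cdot wd = 0$ for some $w \in W$, then $d$ maps to zero in $\pi_0\Fix(A)$. In particular, $\Fix(A) = 0$ if $A$ is coinduced from a proper subgroup.
\end{enumerate}
\end{lemma}

\begin{proof}
The action of $g$ on the colimit over $B\Z$ is induced by the central automorphism $1 \in \Z$ of the identity functor of $B\Z$. It is therefore homotopic to the identity, which gives (1).

A map of commutative rings $f : A \to B$ factors through $\THH(A;g)$ if and only if $fg \simeq f$, and this condition implies $fg^k \simeq f$ for all $k$. So for any two generators there are ring maps in both directions between the corresponding fixed loci, which gives (2). For (3), we have a ring map $A \to \Fix(A)$, and also a ring map $\Fix(A) \to A$ if $g \simeq \mathrm{id}$. For (4), the map $f : A \to \Fix(A)$ satisfies $f(d) = f(d)f(wd) = f(d \cdot wd) = 0$.
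\end{proof}

Part (4) is the computation which Wisdom carries out for the norms of a Tambara functor \cite[Section 3]{Wis25}. We need its analogue for associative rings and arbitrary $W$. We write $\THH(\cC;g)$ for the Hochschild homology of a category twisted by an automorphism $g$, so that $\THH(\Perf(A);g) = \THH(A;g)$.

\begin{lemma}\label{lem:idempotents}
For $g \in W$ and $Y$ a finite $W$-set, the inclusion $Y^g \subset Y$ induces a $Z(g)$-equivariant equivalence, natural in $Y$,
\[
Y^g_+ \otimes \THH(A;g) \simeq \THH\Big( \bigoplus_Y \Perf(A) ; g \Big).
\]
\end{lemma}

\begin{proof}
The inclusion of categories $\bigoplus_{Y^g}\Perf(A) \subset \bigoplus_Y \Perf(A)$ is $Z(g)$-equivariant and natural in $Y$, and so provides the map. The larger category is $\Perf(A^Y)$. The ring $A^Y$ has orthogonal central idempotents $d_y$ for $y \in Y$, with $g d_y = d_{gy}$. For any $A^Y$-bimodule $M$ we have
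\[
\THH(A^Y;M) \simeq \bigoplus_{y \in Y} \THH(A; d_y M d_y).
\]
For $M = (A^Y)_g$, the summand $d_y M d_y$ is cut out by the idempotent $d_y \cdot g d_y$. This idempotent is zero unless $gy = y$, in which case the summand is $A_g$.
\end{proof}

\begin{proposition}\label{prop:THH}
There is an equivalence
\[
\THH^\Phi(A,W) \simeq \bigoplus_{g \,:\, \langle g \rangle = W} \THH(A;g)_{hW}.
\]
In particular, $\THH^\Phi(A,W) = 0$ unless $W$ is cyclic.
\end{proposition}

\begin{proof}
For any category $\cC$ with $W$-action there is a natural decomposition over conjugacy classes
\begin{equation}\label{eq:sectors}
\THH(\cC_{hW}) \simeq \bigoplus_{[g]} \THH(\cC;g)_{hZ(g)} .
\end{equation}
This is the formula of \cite{CCRY22} for the trace of a colimit, as a colimit over the free loop space of $BW$. For a twisted group ring it sorts the terms $a_0w_0 \otimes \dots \otimes a_kw_k$ of the cyclic bar construction by the conjugacy class of $w_0 \cdots w_k$. By Lemma \ref{lem:idempotents},
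\[
\THH(\cC_A(Y)) \simeq \bigoplus_{[g]} \big( Y^g_+ \otimes \THH(A;g) \big)_{hZ(g)}
\]
naturally in $Y$. The right side preserves colimits of genuine $W$-spaces, so we may evaluate it at $Y = E\cP$. The space $E\cP^g$ is empty if $g$ generates $W$, and is contractible otherwise. Hence $\THH(A \rtimes W) \to \THH^\Phi(A,W)$ is the projection onto the summands of \eqref{eq:sectors} indexed by generators.
\end{proof}

\subsection{Passage to $K$-theory}\label{subsec:K}

For the rest of this section we fix $m \geq 2$. Put $A' := \tau_{\geq 0}A$, and form
\[
X_A := \THH^\Phi(A',W)
\]
in cyclotomic spectra. It is connective, and its underlying spectrum is given by Proposition \ref{prop:THH}.

Bounded above spectra are $T(j)$-acyclic for $j \geq 1$, so $A' \to A$ is a $T(j)$-equivalence for those $j$. Such equivalences are closed under tensor products and colimits. Hence $\THH(A';g) \to \THH(A;g)$ is also a $T(j)$-equivalence for $j \geq 1$.

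\begin{proposition}\label{prop:TC}
There is a natural equivalence $L_{T(m)}K^\Phi(A,W) \simeq L_{T(m)}\TC(X_A)$. In particular, $K^\Phi(A,W)$ is $T(m)$-acyclic unless $W$ is cyclic.
\end{proposition}

\begin{proof}
Consider the natural maps
\[
K^\Phi(A,W) \leftarrow K^\Phi(A',W) \to \TC^\Phi(A',W) \to \TC(X_A).
\]
For each subgroup $L$, the map $A' \rtimes L \to A \rtimes L$ is a $T(m)$- and a $T(m-1)$-equivalence, and its source is connective. So the first two maps are $T(m)$-equivalences by Theorem \ref{thm:trace}(1) and (2). The third is a $p$-adic equivalence by Theorem \ref{thm:trace}(3). If $W$ is not cyclic, then $X_A = 0$.
\end{proof}

For cyclic $W$ there are two cases. The Frobenius sends the summand indexed by $g$ to the one indexed by $g^p$, and $g^p$ is again a generator only if $p \nmid |W|$. This is the source of the term $\epsilon$ in Theorem \ref{thm:B}.

\begin{proposition}\label{prop:divisible}
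Let $W$ be cyclic of order divisible by $p$.
\begin{enumerate}
\item We have $L_{T(m)}K^\Phi(A,W) \simeq L_{T(m)}\Sigma (X_A)_{h\bT}$.
\item If an equivariant ring map $A \to B$ is a $T(m)$-equivalence, then so is $K^\Phi(A,W) \to K^\Phi(B,W)$.
\item If $A$ is commutative, then $L_{T(m)}K^\Phi(A,W) = 0$ if and only if $L_{T(m)}\Fix(A) = 0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first show that the Frobenius of $X_A$ is $\bT$-equivariantly null.

Let $Z$ be the pointed set obtained from $W$ by collapsing all non-generators to the base point. Make $\Sigma^\infty Z$ into a cyclotomic spectrum with trivial action and zero Frobenius. Recall that $\THH(\bS[W]) = \Sigma^\infty_+ LBW$, with Frobenius induced by the map $LBW \to (LBW)^{hC_p}$ which runs through a loop $p$ times \cite[Section IV.3]{NS18}. Consider the $\bT$-equivariant map $LBW \to \pi_0 LBW = W \to Z$. No $p$th power generates $W$, so this map intertwines the $p$th power map with the constant self-map of $Z$. Since $Z$ is discrete, there are no coherences to check. We obtain a cyclotomic map $\THH(\bS[W]) \to \Sigma^\infty Z$.

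For any category $\cC$ with $W$-action, the diagonal of $BW$ induces a natural functor
\[
\cC_{hW} \to \cC_{hW} \otimes \Perf(\bS[W]).
\]
On twisted group rings it is $aw \mapsto aw \otimes w$. Apply the symmetric monoidal functor $\THH$ and compose with the map above. This gives cyclotomic maps
\[
\delta : \THH(\cC_{A'}(Y)) \to \THH(\cC_{A'}(Y)) \otimes \Sigma^\infty Z,
\]
natural in $Y$ and $A$, and hence a cyclotomic map $\delta : X_A \to X_A \otimes \Sigma^\infty Z$.

Let $r : \Sigma^\infty Z \to \bS$ be the fold map, which is $\bT$-equivariant but is not claimed to be cyclotomic. On $\THH(A' \rtimes W)$, the map $\delta$ labels the $g$th summand of \eqref{eq:sectors} by the image of $g$ in $Z$. Thus $(1 \otimes r)\delta$ is the projection onto the summands indexed by generators. By the proof of Proposition \ref{prop:THH}, the $\bT$-equivariant self-map $u = (1 \otimes r)\delta$ of $X_A$ is an equivalence.

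The Frobenius of $X_A \otimes \Sigma^\infty Z$ factors through the tensor product of the two Frobenius maps, so it is equivariantly null. Since $\delta$ is cyclotomic, $\delta^{tC_p} \circ \varphi$ is equivariantly null. So is $u^{tC_p} \circ \varphi$, and therefore so is $\varphi$.

By Theorem \ref{thm:trace}(4), $\TC(X_A)$ is now $p$-adically the fiber of $\mathrm{can}$, which is $\Sigma(X_A)_{h\bT}$. Together with Proposition \ref{prop:TC}, this proves (1).

For (2), let $C$ be the cofiber of $X_A \to X_B$. It is connective, and it is $T(m)$-acyclic by Proposition \ref{prop:THH}. By naturality $C$ carries a map $\delta$ for which $(1 \otimes r)\delta$ is an equivalence. The same argument shows that $\TC(C)$ is $p$-adically $\Sigma C_{h\bT}$, which is $T(m)$-acyclic. Now apply Proposition \ref{prop:TC}.

For (3), suppose first that $\Fix(A)$ is $T(m)$-acyclic. Then so is $X_A$, by Proposition \ref{prop:THH} and Lemma \ref{lem:fix}(2), and hence so is $(X_A)_{h\bT}$.

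Conversely, suppose that $(X_A)_{h\bT}$ is $T(m)$-acyclic, and so $K(m)$-acyclic. Since $K(m)$ is complex orientable, there is a Gysin cofiber sequence
\[
K(m) \otimes X_A \to K(m) \otimes (X_A)_{h\bT} \to \Sigma^2 K(m) \otimes (X_A)_{h\bT}.
\]
Thus $X_A$ is $K(m)$-acyclic, and so is its summand $\Fix(A')_{hW}$. It follows that
\[
\big(L_{K(m)}\Fix(A')\big)^{hW} \simeq L_{K(m)}\big(\Fix(A')_{hW}\big) = 0 .
\]
The left side is a ring which maps to $L_{K(m)}\Fix(A)$. So the ring $\Fix(A)$ is $K(m)$-acyclic, and therefore $T(m)$-acyclic.
\end{proof}

\begin{proposition}\label{prop:coprime}
Let $W$ be cyclic of order prime to $p$, and let $A$ be commutative. Then $L_{T(m)}K^\Phi(A,W) = 0$ if and only if $L_{T(m-1)}\Fix(A) = 0$.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:trace}(1) we may assume that $A$ is $p$-local. Then $|W|$ is invertible, so the unit of $\Mod_A(\Fun(BW,\Sp))$ is a retract of the compact generator $A \otimes W_+$. Thus $\Perf(A \rtimes W)$ is a commutative $\Sp_W^\omega$-algebra, naturally in $A$, and the same holds for $A'$. The idempotent $e$ of Lemma \ref{lem:burnside} defines an idempotent of $K_0(A' \rtimes W)_{(p)}$. Multiplication by it is the Burnside ring action of $e$, since for each orbit both actions are induced by the functor $W/L_+ \otimes -$.

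Suppose that $L_{T(m-1)}\Fix(A) = 0$. The spectrum $\THH(A' \rtimes W)$ is a commutative ring with $\bT$-action, and the trace carries $e$ to an idempotent of its homotopy fixed points. So the factor
\[
B := e\,\THH(A' \rtimes W)
\]
is a commutative ring with $\bT$-action. The equivariant map $B \to X_A$ is an equivalence by Lemma \ref{lem:burnside}. By Proposition \ref{prop:THH} and Lemma \ref{lem:fix}(2), $B$ is $T(m-1)$-acyclic. Theorem \ref{thm:classical}(4) then gives $L_{T(m)}K(B) = 0$.

Since $\THH(B)$ is the free commutative ring with $\bT$-action on $B$ \cite{MSV97}, the identity of $B$ extends to a $\bT$-equivariant ring map $\THH(B) \to B$. We obtain ring maps
\[
K(B) \to \THH(B)^{h\bT} \to B^{h\bT} \to B^{t\bT}.
\]
Therefore $X_A^{h\bT}$ and $X_A^{t\bT}$ are $T(m)$-acyclic, and hence so is $\TC(X_A)$. By Proposition \ref{prop:TC}, $K^\Phi(A,W)$ is $T(m)$-acyclic.

Conversely, suppose that $L_{T(m-1)}\Fix(A) \neq 0$. By Lemma \ref{lem:fix}(1) and the invertibility of $|W|$, the map $\Fix(A)^{hW} \to \Fix(A)$ is an equivalence. It identifies $\Fix(A)$ equivariantly with a commutative ring with trivial action. By Theorem \ref{thm:classical}(2) we obtain an equivariant map $A \to E$, where $E$ has trivial action and is a Lubin--Tate theory of height $m-1$ with algebraically closed residue field. This induces a ring map $K^\Phi(A,W) \to K^\Phi(E,W)$, so it suffices to show that the target is not $T(m)$-acyclic.

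The ring $\pi_0E$ contains all $|W|$th roots of unity, so $E[W]$ is a product of copies of $E$ indexed by the characters of $W$. Hence $K(E[W]) \simeq R(W) \otimes K(E)$, where $R(W)$ is the complex representation ring. The Burnside ring acts through its map to $R(W)$. The image of $e$ in $R(W)_{(p)}$ is nonzero, because its character is the indicator function of the set of generators. By Lemma \ref{lem:burnside},
\[
K^\Phi(E,W)_{(p)} \simeq e R(W)_{(p)} \otimes K(E)
\]
is a nonempty sum of copies of $K(E)_{(p)}$. It is not $T(m)$-acyclic by Theorem \ref{thm:classical}(3).
\end{proof}

\section{Redshift and purity}

We now filter $\Perf_G(R)$ by isotropy. The layers are the twisted group rings of the previous section. In the commutative case, the multiplicative structure prevents their contributions from cancelling.

Let $R$ be a ring in $\Sp_G$. For a family $\cF$ of subgroups, let $\Perf_G(R)_\cF$ be the thick subcategory generated by the $R \otimes G/L_+$ with $L \in \cF$. It is an $\Sp_G^\omega$-submodule. All Verdier quotients below are idempotent completed.

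\begin{proposition}\label{prop:layers}
Let $\cF \subset \cF'$ be families whose difference is the conjugacy class of a subgroup $H$, and put $\cM = \Perf_G(R)_{\cF'}/\Perf_G(R)_\cF$. Then, naturally in $R$,
\[
\Phi^G K_G(\cM) \simeq
\begin{cases}
K^\Phi(\Phi^H R, G/H) & \text{if $H$ is normal in $G$,}\\
0 & \text{otherwise.}
\end{cases}
\]
For $m \geq 2$, this spectrum is $T(m)$-acyclic unless $H$ is normal and $G/H$ is cyclic.
\end{proposition}

\begin{proof}
Put $W = W_G H$ and $A = \Phi^H R$. The functor $\Phi^H : \Sp_G \to \Fun(BW,\Sp)$ is symmetric monoidal and preserves colimits. It identifies the quotient of the localizing subcategory generated by the $\cF'$-orbits by the one generated by the $\cF$-orbits with $\Fun(BW,\Sp)$. This is the usual isotropy separation; see for example \cite{AMR24}. Passing to $R$-modules gives
\[
\mathrm{Ind}(\cM) \simeq \Mod_A(\Fun(BW,\Sp)),
\]
with $\Sp_G$ acting through $\Phi^H$.

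For a finite $G$-set $X$ we have $\Phi^H D(X_+) \simeq D(X^H_+)$, naturally in $X$. Taking modules over this ring and passing to left adjoints gives a natural equivalence $\cM(X) \simeq \cC_A(X^H)$. The formula now follows from Lemma \ref{lem:normal}, and the last claim from Proposition \ref{prop:TC}.
\end{proof}

Any chain of families can be refined to one which runs from the empty family to the family of all subgroups, adding one conjugacy class at a time. So $\Phi^G K_G(R)$ has a finite filtration whose layers are the spectra of Proposition \ref{prop:layers}. The top layer is $K(\Phi^G R)$.

\begin{theorem}\label{thm:purity}
Let $m \geq 2$ and let $f : R \to R'$ be a map of rings in $\Sp_G$. Suppose that, for each normal subgroup $N$ with $G/N$ cyclic, $\Phi^N f$ is a $T(m)$-equivalence, and is also a $T(m-1)$-equivalence if $p \nmid |G/N|$. Then $\Phi^G K_G(f)$ is a $T(m)$-equivalence.
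\end{theorem}

\begin{proof}
The map respects the filtrations, so it suffices to consider the layers. By Proposition \ref{prop:layers}, only the layers $K^\Phi(\Phi^N R,G/N)$ with $G/N$ cyclic matter. If $p \mid |G/N|$, apply Proposition \ref{prop:divisible}(2). Otherwise, apply Theorem \ref{thm:trace}(1) to $\Phi^N R \rtimes L \to \Phi^N R' \rtimes L$ for each $L \subset G/N$.
\end{proof}

We now have everything needed for the main theorem.

\begin{theorem}\label{thm:main}
Let $R$ be a commutative ring in $\Sp_G$, and put
\[
h(R) := \max_N \Big( \hgt\,\Fix(\Phi^N R) + \epsilon(|G/N|) \Big),
\]
where $N$ runs through the normal subgroups with $G/N$ cyclic.
\begin{enumerate}
\item For $m \geq 2$, we have $L_{T(m)}\Phi^G K_G(R) \neq 0$ if and only if $m \leq h(R)$.
\item We have $\hgt\,\Phi^G K_G(R) = h(R)$ if $\hgt\,\Phi^G R \geq 0$, or if either side is at least $2$.
\end{enumerate}
\end{theorem}

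\begin{proof}
Fix $m \geq 2$, and call a subgroup \emph{active} if its layer in Proposition \ref{prop:layers} is not $T(m)$-acyclic. We combine Propositions \ref{prop:layers}, \ref{prop:divisible}(3) and \ref{prop:coprime} with Theorem \ref{thm:classical}(1). They show that $N$ is active if and only if it is normal, $G/N$ is cyclic, and
\[
\hgt\,\Fix(\Phi^N R) + \epsilon(|G/N|) \geq m .
\]
So an active subgroup exists if and only if $m \leq h(R)$. If there is none, then $\Phi^G K_G(R)$ is $T(m)$-acyclic by the filtration.

Otherwise choose a maximal active subgroup $N$. Let $\cF$ be the family of subgroups which do not contain $N$, and put
\[
\cQ := \Perf_G(R)/\Perf_G(R)_\cF .
\]
The layers of $\cQ$ are indexed by the conjugacy classes of subgroups containing $N$. By maximality, exactly one of them is active. Hence $\Phi^G K_G(\cQ)$ is not $T(m)$-acyclic. Since $\Perf_G(R)_\cF$ is a tensor ideal, the quotient functor is symmetric monoidal and induces a ring map
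\[
\Phi^G K_G(R) \to \Phi^G K_G(\cQ).
\]
Therefore the source is not $T(m)$-acyclic either. This proves (1), and hence (2) when either side is at least $2$.

Finally, suppose that $\hgt\,\Phi^G R \geq 0$. The term $N = G$ gives $h(R) \geq 1$, by Lemma \ref{lem:fix}(3). The quotient by the family of proper subgroups gives a ring map $\Phi^G K_G(R) \to K(\Phi^G R)$, and its target has height at least $1$ by Theorem \ref{thm:classical}(3). So both sides are at least $1$. If neither is at least $2$, then both equal $1$.
\end{proof}

\begin{remark}\label{rem:modules}
If $\cM$ is any module over $\Perf_G(R)$, then $\Phi^G K_G(\cM)$ is a module over $\Phi^G K_G(R)$. It is therefore $T(m)$-acyclic for $m > \max(h(R),1)$. For example, let $\cC$ be an $E$-linear category with $E$-linear $G$-action. We may take $\cM = \cC^{hG}$ and $R$ the Borel completion of $E$. Then $K_G(\cM)$ has fixed points $K(\cC^{hH})$, and is the equivariant $K$-theory used in \cite{CMNN24}.
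\end{remark}

\section{Applications}

We first explain how norms simplify Theorem \ref{thm:main}, and then evaluate the formula in examples.

\subsection{Normed rings}

Suppose that $R$ is a commutative ring $G$-spectrum with all the norms of \cite{HHR16}. Then $G/H \mapsto \Phi^H R$ is a covariant functor from the orbit category to commutative rings; see for example \cite{Wim19}. In particular, normal subgroups $N' \subset N$ give a $G$-equivariant ring map $\Phi^{N'}R \to \Phi^N R$. If $G/N'$ is cyclic, this induces a ring map on fixed loci, and so
\begin{equation}\label{eq:monotone}
\hgt\,\Fix(\Phi^{N}R) \leq \hgt\,\Fix(\Phi^{N'}R).
\end{equation}
Thus $h(R)$ is computed by the minimal subgroups $N$ for each of the two values of $\epsilon$. For cyclic groups this reads as follows, where $R^e$ is the underlying ring of $R$.

\begin{corollary}\label{cor:normed}
Let $G$ be cyclic with Sylow $p$-subgroup $P$, let $R$ have all norms, and let $m \geq 2$. Then $\Phi^G K_G(R)$ is $T(m)$-acyclic if and only if
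\[
L_{T(m-1)}\Fix(\Phi^P R) = 0 \quad \text{and} \quad L_{T(m)}\Fix(R^e) = 0 .
\]
If $P$ is trivial, the first condition implies the second.
\end{corollary}

\begin{proof}
The subgroups of index prime to $p$ are those containing $P$. If $P$ is nontrivial, then the trivial subgroup has index divisible by $p$. Now apply \eqref{eq:monotone} and Theorem \ref{thm:main}(1). The last sentence is Theorem \ref{thm:classical}(1).
\end{proof}

\subsection{Examples}\label{subsec:examples}

We begin with cases in which the obvious guess is right.

\begin{corollary}
Let $G$ be perfect and $m \geq 2$. For every ring $R$ in $\Sp_G$, the map $\Phi^G K_G(R) \to K(\Phi^G R)$ is a $T(m)$-equivalence. If $R$ is commutative and $\hgt\,\Phi^G R \geq 0$, then $\hgt\,\Phi^G K_G(R) = \hgt\,\Phi^G R+1$.
\end{corollary}

\begin{proof}
The only normal subgroup with cyclic quotient is $G$ itself. Apply Proposition \ref{prop:layers} and Theorem \ref{thm:main}.
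\end{proof}

\begin{example}
Let $G$ be arbitrary, and let $R$ be the inflation of a commutative ring $A$ with $\hgt(A) \geq 0$. Each $\Phi^N R$ is $A$ with the trivial action, so its fixed locus has height $\hgt(A)$ by Lemma \ref{lem:fix}(3). Thus $\hgt\,\Phi^G K_G(R) = \hgt(A)+1$.
\end{example}

In the remaining examples $E$ is a Lubin--Tate theory of height $n \geq 1$, and $\underline{E}$ is the Borel completion of $E$ with the trivial action.

\begin{example}
Let $G$ be an abelian $p$-group of rank $r \leq n$. By \cite{BHN19}, $\Phi^N \underline{E}$ has height $n - \mathrm{rk}(N)$ for each $N \subset G$. The term $N = G$ of $h(\underline{E})$ is therefore $n+1-r$. A proper subgroup with cyclic quotient has rank at least $r-1$ and has $\epsilon = 0$, so it contributes at most $n+1-r$. Hence
\[
\hgt\,\Phi^G K_G(\underline{E}) = n+1-r .
\]
By Remark \ref{rem:modules}, the same upper bound holds for every $E$-linear category with $G$-action. For $r \geq 1$, the vanishing at height $n+1$ follows from \cite[Theorem C]{CMNN24}.
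\end{example}

The last two examples show that both kinds of correction term are needed. Both are Borel-complete commutative rings, and so they have all norms.

\begin{example}
Let $G = C_\ell$ for a prime $\ell \neq p$, and let $R = \underline{E}$. Then $\Phi^G R = E^{tC_\ell} = 0$. The fixed locus of the underlying ring has height $n$, so $\hgt\,\Phi^G K_G(R) = n+1$.
\end{example}

\begin{example}
Let $G = C_p$ act on the circle $S^1$ by rotation, let $n \geq 2$, and put $R = D(S^1_+) \otimes \underline{E}$. The circle is a finite free $G$-complex, so $\Phi^G R = 0$. However, a rotation is homotopic to the identity. By Lemma \ref{lem:fix}(3), the fixed locus of the underlying ring $E^{S^1}$ has height $n$. Thus $\hgt\,\Phi^G K_G(R) = n$.

The same rotation action appears in Mathew's counterexample to base change for $\THH$ \cite{Mat17}, and cochains on the circle play a related role in \cite{BHLS23}.
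\end{example}

When $\Phi^G R$ has height $-1$ and $h(R) \leq 1$, Theorem \ref{thm:main} shows only that $\Phi^G K_G(R)$ has height at most $1$. The passage to connective covers loses rational information, so our method does not decide the following.

\begin{problem}
Let $R$ be a commutative ring $G$-spectrum with $\hgt\,\Phi^G R = -1$ and $h(R) \leq 1$. Determine whether $\Phi^G K_G(R)$ has height $-1$, $0$ or $1$.
\end{problem}

\begin{thebibliography}{CMNN24}

\bibitem[ABG+18]{ABG18} V. Angeltveit, A. Blumberg, T. Gerhardt, M. Hill, T. Lawson and M. Mandell, \emph{Topological cyclic homology via the norm}, Doc. Math. 23 (2018).

\bibitem[AMR24]{AMR24} D. Ayala, A. Mazel-Gee and N. Rozenblyum, \emph{Stratified noncommutative geometry}, Mem. Amer. Math. Soc. 297 (2024).

\bibitem[AR08]{AR08} C. Ausoni and J. Rognes, \emph{The chromatic red-shift in algebraic $K$-theory}, Enseign. Math. (2) 54 (2008).

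\bibitem[Bar17]{Bar17} C. Barwick, \emph{Spectral Mackey functors and equivariant algebraic $K$-theory (I)}, Adv. Math. 304 (2017).

\bibitem[BGS20]{BGS20} C. Barwick, S. Glasman and J. Shah, \emph{Spectral Mackey functors and equivariant algebraic $K$-theory, II}, Tunis. J. Math. 2 (2020).

\bibitem[BHLM26]{BHLM26} R. Burklund, M. Hausmann, I. Levy and L. Meier, \emph{Periodicity in $G$-spectra}, arXiv:2612.04707.

\bibitem[BHLS23]{BHLS23} R. Burklund, J. Hahn, I. Levy and T. Schlank, \emph{$K$-theoretic counterexamples to Ravenel's telescope conjecture}, arXiv:2310.17459.

\bibitem[BHN+19]{BHN19} T. Barthel, M. Hausmann, N. Naumann, T. Nikolaus, J. Noel and N. Stapleton, \emph{The Balmer spectrum of the equivariant homotopy category of a finite abelian group}, Invent. Math. 216 (2019).

\bibitem[BS17]{BS17} P. Balmer and B. Sanders, \emph{The spectrum of the equivariant stable homotopy category of a finite group}, Invent. Math. 208 (2017).

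\bibitem[BSY22]{BSY22} R. Burklund, T. Schlank and A. Yuan, \emph{The chromatic Nullstellensatz}, arXiv:2207.09929.

\bibitem[CCRY22]{CCRY22} S. Carmeli, B. Cnossen, M. Ramzi and L. Yanovski, \emph{Characters and transfer maps via categorified traces}, arXiv:2210.17364.

\bibitem[CMM21]{CMM21} D. Clausen, A. Mathew and M. Morrow, \emph{$K$-theory and topological cyclic homology of henselian pairs}, J. Amer. Math. Soc. 34 (2021).

\bibitem[CMNN24]{CMNN24} D. Clausen, A. Mathew, N. Naumann and J. Noel, \emph{Descent and vanishing in chromatic algebraic $K$-theory via group actions on ring spectra}, Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024); arXiv:2011.08233.

\bibitem[DGM13]{DGM13} B. Dundas, T. Goodwillie and R. McCarthy, \emph{The local structure of algebraic $K$-theory}, Springer, 2013.

\bibitem[Hah16]{Hah16} J. Hahn, \emph{On the Bousfield classes of $H_\infty$-ring spectra}, arXiv:1612.04386.

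\bibitem[HHR16]{HHR16} M. Hill, M. Hopkins and D. Ravenel, \emph{On the nonexistence of elements of Kervaire invariant one}, Ann. of Math. 184 (2016).

\bibitem[HN20]{HN20} L. Hesselholt and T. Nikolaus, \emph{Topological cyclic homology}, in Handbook of homotopy theory, CRC Press, 2020.

\bibitem[HR26]{HR26} K. Hilman and M. Ramzi, \emph{Equivariant localizing motives and multiplicative norms on algebraic $K$-theory}, arXiv:2603.15873.

\bibitem[HS96]{HS96} M. Hovey and H. Sadofsky, \emph{Tate cohomology lowers chromatic Bousfield classes}, Proc. Amer. Math. Soc. 124 (1996).

\bibitem[Jin26]{Jin26} Y. Jin, \emph{Chromatic purity of dualizable categories}, arXiv:2609.26497.

\bibitem[LMMT24]{LMMT24} M. Land, A. Mathew, L. Meier and G. Tamme, \emph{Purity in chromatically localized algebraic $K$-theory}, J. Amer. Math. Soc. 37 (2024).

\bibitem[LRRV19]{LRRV19} W. L\"uck, H. Reich, J. Rognes and M. Varisco, \emph{Assembly maps for topological cyclic homology in group algebras}, J. Reine Angew. Math. 755 (2019).

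\bibitem[Mat17]{Mat17} A. Mathew, \emph{THH and base-change for Galois extensions of ring spectra}, Algebr. Geom. Topol. 17 (2017).

\bibitem[Mit90]{Mit90} S. Mitchell, \emph{The Morava $K$-theory of algebraic $K$-theory spectra}, $K$-Theory 3 (1990).

\bibitem[MSV97]{MSV97} J. McClure, R. Schw\"anzl and R. Vogt, \emph{$THH(R) \cong R \otimes S^1$ for $E_\infty$ ring spectra}, J. Pure Appl. Algebra 121 (1997).

\bibitem[NS18]{NS18} T. Nikolaus and P. Scholze, \emph{On topological cyclic homology}, Acta Math. 221 (2018).

\bibitem[Tho92]{Tho92} R. Thomason, \emph{Une formule de Lefschetz en $K$-th\'eorie \'equivariante alg\'ebrique}, Duke Math. J. 68 (1992).

\bibitem[Wim19]{Wim19} C. Wimmer, \emph{A model for genuine equivariant commutative ring spectra away from the group order}, arXiv:1905.12420.

\bibitem[Wis25]{Wis25} N. Wisdom, \emph{Clarification and coinduction of Tambara functors}, arXiv preprint, May 2025.

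\bibitem[Yua21]{Yua21} A. Yuan, \emph{Examples of chromatic redshift in algebraic $K$-theory}, arXiv:2111.10837.

\end{thebibliography}

\end{document}
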